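\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Int}{\operatorname{int}}

\title{From pseudo-isotopies to non-smoothable loops on small 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed simply connected smooth 4-manifold. If $X$ is definite and $b_2(X)=n\ge1$, we show that the cokernel of $\pi_1\Diff(X)\to\pi_1\Homeo(X)$ has a free abelian summand of rank $n+\binom n3$. In particular, $\CP^2$ has a loop of homeomorphisms no nonzero multiple of which is smoothable. The same construction gives smooth 6-manifolds that fiber over $S^2$ topologically but not smoothly, pseudo-isotopies of infinite order, and non-smoothable families whose fibers have small signature. A variant shows that the map on $\pi_1$ is never surjective when $b_2(X)>0$. The main obstruction is a Borsuk--Ulam-type constraint from families Seiberg--Witten theory, used when the Dirac index is zero.
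\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One way to measure the gap between the smooth and topological categories in dimension four is to compare $\Diff(X)$ with $\Homeo(X)$. This is hardest when $X$ is small, since few gauge-theoretic invariants are then available. Konno, Mallick and Taniguchi \cite{KMT} reach several exotic phenomena on small 4-manifolds by using a \emph{constraint} in place of an invariant. A smooth family of 4-manifolds carries an equivariant monopole map, and a Borsuk--Ulam argument bounds the index of the Dirac operator. A topological family that violates the bound cannot be smoothed. In this way they find non-smoothable homeomorphisms of $\CP^2\#n\bCP^2$ for $n\ge10$.

This article applies that idea to the next homotopy group, that is, to the map
\[
i_*:\pi_1\Diff(X)\longrightarrow\pi_1\Homeo(X).
\]
The contradiction in \cite{KMT} comes from a spin$^c$ structure of positive index, and on $\bCP^2$ there is none. When the index is zero, however, the Borsuk--Ulam identity still says something, as Baraglia observed \cite{B21,B23}. Our guiding principle is the following. \emph{In a smooth family of negative definite 4-manifolds, a Dirac operator of index zero has trivial determinant line. In a topological family over $S^2$, the characteristic number that would compute the degree of this line can be changed, by summing the total space with $\CP^3$ along a 2-sphere.} The sum destroys the fibration. The pseudo-isotopy theorem of Perron and Quinn restores it, but only topologically.

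Throughout, $X$ is a closed, oriented, simply connected, smooth 4-manifold. A loop of homeomorphisms is \emph{smoothable} if its class lies in the image of $i_*$. A topological fiber bundle is \emph{smoothable} if it is isomorphic to a smooth fiber bundle, with any smooth structure on the fiber. We now describe the results.

\subsection{Non-smoothable loops on definite 4-manifolds}
Baraglia and Konno \cite{BK23} proved that $i_*$ is not surjective for the $K3$ surface. Dehn twists along Seifert manifolds give examples with boundary \cite{KMTd}. Lin and Xie \cite{LX} showed that $\Diff\hookrightarrow\Homeo$ is not a weak equivalence for any compact orientable 4-manifold, but this does not say that $i_*$ fails to be onto. The recent exotic diffeomorphism of $S^4$ \cite{KPT} concerns injectivity on $\pi_0$. See \cite{Ko} for a survey. To our knowledge, no non-smoothable loop has been exhibited on a closed simply connected definite 4-manifold. Our main result gives many such loops on all of them except homotopy spheres.

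\begin{thm}\label{main}
Suppose that $X$ has definite intersection form and $b_2(X)=n\ge1$. Then the cokernel of $i_*$ has a direct summand isomorphic to $\Z^{n+\binom n3}$. In particular,
\[
\pi_1\Diff(\CP^2)\otimes\Q\longrightarrow\pi_1\Homeo(\CP^2)\otimes\Q
\]
is not surjective.
\end{thm}

By contrast, every homeomorphism of $\CP^2$ is isotopic to a diffeomorphism \cite{Pe,Q86}. Our loops can be supported in small pieces of $X$, which gives the following.

\begin{cor}\label{disk}
Let $W$ be an oriented disk bundle over $S^2$ with nonzero Euler number. Then the cokernel of $\pi_1\Diff_\partial(W)\to\pi_1\Homeo_\partial(W)$ contains an element of infinite order.
\end{cor}

\begin{rem}
The constraint we use (Theorem~\ref{constraint}) is due to Baraglia. Summing 6-manifolds along 2-spheres is a classical operation in the spirit of Wall's classification \cite{W66}. In high dimensions, bundles over spheres with prescribed Pontryagin numbers are built by surgery and pseudo-isotopy theory, and the closest example we know is the smooth $\mathbb{HP}^2$-bundle over $S^4$ of \cite{KKR}. The contribution here is to carry out such a construction with 4-dimensional fiber, where it works only topologically, and to set it against the gauge-theoretic constraint.
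\end{rem}

\subsection{Six-manifolds that fiber only topologically}
The bundles in Theorem~\ref{main} have smoothable total spaces, so the Kirby--Siebenmann class of the total space does not detect them. For $\CP^2$, the obstruction depends only on the total space.

\begin{thm}\label{six}
There are closed, simply connected, smooth 6-manifolds $M_k$, $k\ge2$, pairwise non-homeomorphic, such that:
\begin{enumerate}
\item[(a)] $M_k$ is the total space of a topological $\CP^2$-bundle over $S^2$;
\item[(b)] $M_k$ is not homeomorphic to the total space of any smooth fiber bundle over $S^2$.
\end{enumerate}
\end{thm}

\subsection{Pseudo-isotopies of infinite order}
Let $P(X)$ be the group of diffeomorphisms of $X\times I$ that are the identity near $X\times0$. By Cerf's theorem \cite{Ce}, the analogous group is connected for simply connected manifolds of dimension at least five. In dimension four it can be disconnected, because there are exotic diffeomorphisms \cite{Ru}. The pseudo-isotopies below have a different origin: both of their ends are the identity.

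\begin{thm}\label{pseudo}
Suppose that $X$ is definite and $b_2(X)=n\ge1$. Then $\pi_0P(X)$ contains a subgroup $\Z^{n+\binom n3}$ represented by diffeomorphisms that are the identity near both ends of $X\times I$.
\end{thm}

\subsection{Indefinite fibers}
When $b^+>0$, the constraint is effective only if the monodromy twists $H^+$, as in \cite{KMT}. Non-smoothable families over tori were found in this way for fibers with $|\sigma|>8$ \cite{KKN,B21}. Combining our loops with diffeomorphisms that reverse $H^+$, we reach the range $1\le|\sigma|\le8$ as well.

\begin{thm}\label{indef}
Let $X=p\CP^2\#q\bCP^2$ with $p\ne q$, and let $r=\min(p,q)$. There is a non-smoothable topological $X$-bundle over $T^r\times S^2$ whose total space is a smoothable manifold.
\end{thm}

If we allow the total space to be non-smoothable, the construction applies to every intersection form.

\begin{thm}\label{all}
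For every $X$, the cokernel of $i_*$ surjects onto $H_2(X;\Z/2)$. In particular, $i_*$ is not surjective if $b_2(X)>0$.
\end{thm}

\begin{rem}
Theorem~\ref{all} uses no gauge theory. It is close in spirit to the work of Orson, Powell and Randal-Williams \cite{OPR} on Kirby--Siebenmann invariants of pseudo-isotopies, and it may be known to experts. For the standard $S^4$ the map $i_*$ is onto, because $\Homeo(S^4)/O(5)\simeq\mathrm{Top}(4)/O(4)$ is simply connected \cite[Chapter~8]{FQ}. So the surjectivity of $i_*$ is decided for every closed simply connected 4-manifold other than a possible exotic sphere.
\end{rem}

\subsection{Questions}
We do not compute the cokernel of $i_*$, and for indefinite $X$ our obstructions take values in $\Z/2$. This leaves the following.

\begin{ques}
Is the cokernel of $i_*$ infinite for $S^2\times S^2$ or $\CP^2\#\bCP^2$?
\end{ques}

\begin{ques}
Does the cokernel of $i_*$ have rank exactly one for $\CP^2$?
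\end{ques}

\section{Main ingredients}

\subsection{Two characteristic numbers}
A topological manifold has rational Pontryagin classes and a Kirby--Siebenmann class $\ks\in H^4(-;\Z/2)$. Both are stable characteristic classes of the tangent microbundle, and $\ks$ vanishes on smooth manifolds \cite{KS}. For a closed oriented topological 6-manifold $M$ and $u\in H^2(M;\Z)$, put
\[
I_M(u)=\tfrac1{48}\langle u^3-u\,p_1(M),[M]\rangle\in\Q,\qquad
K_M(u)=\langle u\,\ks(M),[M]\rangle\in\Z/2 .
\]
These are oriented bordism invariants of the pair $(M,u)$.

Write $S^2=D_+\cup D_-$. For a homeomorphism $\phi$ of $X\times S^1$, let $M(\phi)$ be obtained by gluing $z\in\partial(X\times D_+)$ to $\phi(z)\in\partial(X\times D_-)$. We identify $X$ with the slice over the center of $D_-$. A loop $\gamma$ in $\Homeo(X)$ based at the identity gives the map $\hat\gamma(x,\theta)=(\gamma_\theta(x),\theta)$ and the bundle $E_\gamma=M(\hat\gamma)\to S^2$.

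Let $E\to S^2$ be any bundle with fiber $X$, and let $t\in H^2(E;\Z)$ be the pullback of the positive generator. The Serre spectral sequence lies in even degrees, so for $R=\Z$ or $\Z/2$ we have an exact sequence
\begin{equation}\label{serre}
0\to R\,t\to H^2(E;R)\to H^2(X;R)\to0 .
\end{equation}
Define
\[
\cC(X)=\{c\in H^2(X;\Z)\mid c\equiv w_2(X) \bmod 2,\ c^2=\sigma(X)\}.
\]
These are the first Chern classes of the spin$^c$ structures whose Dirac operator has index zero.

\begin{lem}\label{hom}
Let $u\in H^2(E_\gamma;\Z)$ be a lift of $c\in H^2(X;\Z)$. Then $K_\gamma(c):=K_{E_\gamma}(u)$ does not depend on the lift. If $c\in\cC(X)$, neither does $\Phi_\gamma(c):=I_{E_\gamma}(u)$. The resulting maps
\[
\Phi:\pi_1\Homeo(X)\to\Q^{\cC(X)},\qquad K:\pi_1\Homeo(X)\to\operatorname{Hom}(H^2(X;\Z),\Z/2)
\]
are homomorphisms.
\end{lem}

\begin{proof}
The class $t$ is Poincar\'e dual to a fiber, which has a product neighborhood. Hence $t^2=0$, and the classes $u^2t$, $p_1t$ and $\ks\cdot t$ evaluate to $c^2$, $3\sigma(X)$ and $0$. Therefore
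\[
I_{E_\gamma}(u+kt)=I_{E_\gamma}(u)+\tfrac{k}{16}\bigl(c^2-\sigma(X)\bigr),\qquad K_{E_\gamma}(u+kt)=K_{E_\gamma}(u).
\]
This proves independence of the lift.

The complement of three open balls in $S^3$ is homotopy equivalent to $S^2\vee S^2$. Two loops $\gamma,\gamma'$ define an $X$-bundle over it, whose total space is a bordism from $E_\gamma\sqcup E_{\gamma'}$ to $E_{\gamma\gamma'}$. The class $c$ extends over this bordism, since the Serre spectral sequence again lies in even degrees. Additivity follows from bordism invariance.
\end{proof}

\subsection{A constraint from families Seiberg--Witten theory}
For a bundle $E\to B$ with fiber $X$, let $H^+(E)\to B$ be a maximal positive definite subbundle of the flat bundle with fiber $H^2(X;\R)$. Up to isomorphism it depends only on the monodromy.

\begin{thm}[Baraglia \cite{B21}]\label{constraint}
Let $E\to B$ be a smooth bundle with fiber $X$ over a closed connected manifold. Suppose that the vertical tangent bundle has a spin$^c$ structure whose first Chern class restricts on a fiber to an element of $\cC(X)$. Let $D\in K(B)$ be the index of the family of Dirac operators. Then
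\[
w_{b^+(X)}(H^+(E))\cup c_1(D)=0\quad\text{in }H^*(B;\Z/2).
\]
If $b^+(X)=0$, then $c_1(D)=0$ in $H^2(B;\Z)$.
\end{thm}

\begin{proof}
We include the argument, which is the $U(1)$-equivariant form of the Borsuk--Ulam argument in \cite[Section~2.1]{KMT}. Finite-dimensional approximation of the families monopole map \cite{Sz,BK22} gives a $U(1)$-equivariant map of Thom spaces over $B$,
\[
\psi:\mathrm{Th}(V_0\oplus V_1)\longrightarrow\mathrm{Th}(V_0\oplus H^+(E)\oplus V_1').
\]
Here $V_0$ is a trivial real bundle, and $U(1)$ acts trivially on $V_0$ and $H^+(E)$. The bundles $V_1,V_1'$ are complex, with the scalar action, and $[V_1]-[V_1']=D$. On fixed points, $\psi$ is induced by the inclusion $V_0\subset V_0\oplus H^+(E)$. Since the index is zero, $V_1$ and $V_1'$ have the same rank $m$, and we may assume $m\ge1$.

Use coefficients $\Z$ if $b^+(X)=0$, and $\Z/2$ in general. We have $H^*_{U(1)}(B)=H^*(B)[x]$ with $\deg x=2$. The Thom class of the target pulls back to $\alpha$ times the Thom class of the source, for some $\alpha\in H^*(B)[x]$. Restricting to fixed points gives
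\[
\alpha\cdot\bigl(x^m+c_1(V_1)x^{m-1}+\cdots\bigr)=e\cdot\bigl(x^m+c_1(V_1')x^{m-1}+\cdots\bigr),
\]
where $e\in H^{b^+}(B)$ is the Euler class of $H^+(E)$, and $e=1$ if $b^+=0$. The second factor on the left is monic of degree $m$ in $x$. So $\alpha$ has degree zero in $x$, and the coefficients of $x^m$ give $\alpha=e$. The coefficients of $x^{m-1}$ then give $e\cdot(c_1(V_1)-c_1(V_1'))=0$.
\end{proof}

Suppose that $B=S^2$, and let $u$ be the first Chern class of the vertical spin$^c$ structure. The vertical tangent bundle $T^v$ is stably isomorphic to $TE$. The families index theorem \cite{AS} therefore gives
\begin{equation}\label{index}
\langle c_1(D),[S^2]\rangle=\langle e^{u/2}\hat A(T^v),[E]\rangle=I_E(u),
\end{equation}
up to an overall sign convention that plays no role below.

\begin{cor}\label{vanish}
Let $E\to S^2$ be a smooth bundle whose fiber $X$ is negative definite. Then $I_E(u)=0$ for every $u\in H^2(E;\Z)$ that restricts to an element of $\cC(X)$. In particular, $\Phi$ vanishes on smoothable loops.
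\end{cor}

\begin{proof}
By \eqref{serre}, one of $u$ and $u+t$ reduces to $w_2(E)=w_2(T^v)$. That class is the first Chern class of a vertical spin$^c$ structure, so $I_E$ vanishes on it by Theorem~\ref{constraint} and \eqref{index}. By the proof of Lemma~\ref{hom}, $I_E(u)=I_E(u+t)$. Finally, a smoothable loop is homotopic to a smooth loop of diffeomorphisms, which defines a smooth bundle.
\end{proof}

\subsection{Input from the topological category}
We use the following three results.

\begin{thm}[The $h$-cobordism theorem; see \cite{Sm} and {\cite[Essay~III]{KS}}]\label{hcob}
In the smooth or the topological category, let $Z$ be a compact simply connected 6-dimensional $h$-cobordism, with a given product structure over the boundary of one end. Then that structure extends to a product structure on $Z$.
\end{thm}

\begin{thm}[Perron \cite{Pe}, Quinn \cite{Q86}; see the correction in \cite{GG}]\label{PQ}
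Let $W$ be a compact simply connected 4-manifold. The group of homeomorphisms of $W\times I$ that are the identity on $W\times0\cup\partial W\times I$ is path connected.
\end{thm}

\begin{thm}[Jupp \cite{Ju}]\label{jupp}
For each $w\in\Z/2$, there is a closed, oriented, simply connected topological 6-manifold $N$ with the homology groups of $\CP^3$, such that $w_2(N)=wh$ and $K_N(h)=1$ for a generator $h$ of $H^2(N;\Z)$.
\end{thm}

Indeed, Jupp realizes every system of invariants that satisfies $u^3\equiv(p_1+24T)u \pmod{48}$ for all integral lifts $u$ of $w_2$ and $T$ of $\ks$. Take $H^2=\Z h$, $H^3=0$, $h^3=0$, $p_1h=24$ and $\ks\ne0$. Theorem~\ref{jupp} is needed only for Theorem~\ref{all}.

\section{Loops from sums along 2-spheres}

\subsection{From pseudo-isotopies to loops}
Identify $D_+$ with $I\times I$, with coordinates $(v,s)$. Let $F$ be a homeomorphism of $X\times I$ that is the identity on both ends. Let $\hat F$ be the homeomorphism of $X\times\partial(I\times I)$ that equals $F$ on the side $s=1$ and the identity on the other three sides. Put $M_F=M(\hat F)$.

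\begin{lem}\label{straighten}
Let $F_s$ be a path from $\id$ to $F$ through homeomorphisms that are the identity on $X\times0$, and let $\gamma_s=(F_s|_{X\times1})^{-1}$. Then there is a homeomorphism $M_F\to E_\gamma$ that is the identity on $X\times D_-$. If $F_s$ is a smooth path in $P(X)$, then $E_\gamma$ is a smooth bundle.
\end{lem}

\begin{proof}
Define a homeomorphism $G$ of $X\times I\times I$ by $G(x,v,s)=(F_s(x,v),s)$. It is the identity on the sides $v=0$ and $s=0$. It equals $F$ on the side $s=1$, and it is given by $\gamma^{-1}$ on the side $v=1$. So $\hat F\circ G^{-1}=\hat\gamma$ on the boundary. Hence $G$ on $X\times D_+$ and the identity on $X\times D_-$ define a homeomorphism $M(\hat F)\to M(\hat\gamma)$. In the smooth case, $\gamma$ is a smooth loop of diffeomorphisms.
\end{proof}

\subsection{The construction}
Fix the following data:
\begin{itemize}
\item a compact simply connected smooth submanifold $W\subset X$ of codimension zero, possibly $W=X$, and a class $a\in H_2(W;\Z)$;
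\item a closed, oriented, simply connected topological 6-manifold $N$ with the homology groups of $\CP^3$, and a generator $h\in H^2(N;\Z)$, such that $w_2(N)\equiv(a\cdot a)h \bmod 2$.
\end{itemize}

By the Hurewicz theorem and general position, $a$ is represented by a smoothly embedded 2-sphere in the interior of $W\times D_+$. Similarly, there is an embedded 2-sphere in $N$ on which $h$ evaluates to $1$ and which has a disk bundle neighborhood. This is clear if $N$ is smooth. In general, $N$ has a handle decomposition, and the interior of the union of the handles of index at most two is smoothable because its $H^4$ vanishes \cite{KS}. That open set carries $\pi_2(N)$, and we choose the sphere inside it.

Oriented real bundles of rank four over $S^2$ are classified by $w_2$. Each has a trivial line summand, and hence an orientation-reversing automorphism. So we can identify the two tubular neighborhoods with a single disk bundle $U$, by a map that reverses the ambient orientation and preserves the orientation of the sphere. Set
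\[
N^\circ=N\setminus\Int U,\qquad M(a,N)=\bigl((X\times S^2)\setminus\Int U\bigr)\cup_{\partial U}N^\circ .
\]
If $N$ is smooth, we make these choices smoothly, and $M(a,N)$ is a smooth manifold.

\begin{prop}\label{build}
\begin{enumerate}
\item[(i)] There is a homeomorphism $F$ of $X\times I$, supported in $W\times I$ and equal to the identity on both ends, with $M(a,N)\cong M_F$. If $N$ is smooth, $F$ is a diffeomorphism.
\item[(ii)] There is a loop $\gamma=\gamma(a,N)$ of homeomorphisms supported in $W$, and a homeomorphism $M(a,N)\cong E_\gamma$ that is the identity on $X\times D_-$ and on $(X\setminus\Int W)\times S^2$.
\item[(iii)] Write $y=\langle c,a\rangle$. Then $K_\gamma(c)=K_N(yh)$ for $c\in H^2(X;\Z)$, and $\Phi_\gamma(c)=I_N(yh)$ for $c\in\cC(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $A=(W\times D_+)\setminus\Int U$ and $Z=A\cup_{\partial U}N^\circ$. Then $\partial Z=\partial(W\times D_+)$. Let $W_0=W\times\{\mathrm{pt}\}$ be a slice over a point of $\partial D_+$. We claim that $W_0\hookrightarrow Z$ is a homotopy equivalence.

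The manifold $\partial U$ is an $S^3$-bundle over $S^2$. It is simply connected, and its homology is $\Z$ in degrees $0,2,3,5$ and zero otherwise. By van Kampen's theorem, $A$, $N^\circ$ and $Z$ are simply connected. So it suffices to show that $H_*(Z,W_0)=0$.

Let $Q$ be either $U$ or $N^\circ$. Then $H_*(Q,\partial U)$ is $\Z$ in degrees $4$ and $6$ and zero otherwise. For $U$ this is the Thom isomorphism. For $N^\circ$ it follows from $H_*(N^\circ,\partial U)\cong H_*(N,U)$, since the sphere generates $H_2(N)$. By duality, $H_k(Q)=0$ for $k\ge3$. Hence
\begin{equation}\label{bdry}
\partial:H_{k+1}(Q,\partial U)\to H_k(\partial U)\ \text{ is an isomorphism for }k=3,5 .
\end{equation}
The connecting map of the triple $(A\cup Q,A,W_0)$ is the composition
\[
H_{k+1}(A\cup Q,A)\cong H_{k+1}(Q,\partial U)\xrightarrow{\ \partial\ }H_k(\partial U)\to H_k(A,W_0).
\]
For $Q=U$ it is an isomorphism for all $k$, because $H_*(W\times D_+,W_0)=0$. Thus $H_k(A,W_0)=0$ for $k\ne3,5$, and $H_k(\partial U)\to H_k(A,W_0)$ is an isomorphism for $k=3,5$. By \eqref{bdry}, the connecting map is also an isomorphism for all $k$ when $Q=N^\circ$. This proves the claim.

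It follows that $Z$ is a simply connected $h$-cobordism from the side $W\times I\times0$ to the side $W\times I\times1$, with a product structure over $\partial(W\times I)$. By Theorem~\ref{hcob}, there is a homeomorphism $Z\to W\times I\times I$ that is the identity on all of $\partial Z$ except the side $s=1$. It is a diffeomorphism if $N$ is smooth. Write its restriction to the side $s=1$ as $F^{-1}$. Extending all maps by the identity outside $W$, we obtain $M(a,N)\cong M_F$.

(ii) By Theorem~\ref{PQ}, there is a path $F_s$ as in Lemma~\ref{straighten} that is supported in $W\times I$. The homeomorphism constructed in that lemma is then the identity outside $W$.

(iii) Take $\bigl((X\times S^2)\sqcup N\bigr)\times I$, and attach $U\times I$ to its top boundary along the two copies of $U$. This gives an oriented bordism $\mathcal W$ from $(X\times S^2)\sqcup N$ to $M(a,N)$, and $\mathcal W\simeq(X\times S^2)\cup_UN$. The pullback of $c$ to $X\times S^2$ and the class $yh$ on $N$ agree on $U$. By the Mayer--Vietoris sequence, they extend to a class on $\mathcal W$. Its restriction $u$ to $M(a,N)$ is a lift of $c$.

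On $X\times S^2$ the classes $c^3$, $c\,p_1$ and $\ks$ vanish. Bordism invariance gives $I_{M(a,N)}(u)=I_N(yh)$ and $K_{M(a,N)}(u)=K_N(yh)$.
\end{proof}

The main case is $N=\CP^3$, which is allowed whenever $a\cdot a$ is even. We write $\gamma_a=\gamma(a,\CP^3)$. Since $p_1(\CP^3)=4h^2$, we have
\begin{equation}\label{formula}
\Phi_{\gamma_a}(c)=\frac{y^3-4y}{48},\qquad y=\langle c,a\rangle .
\end{equation}

\section{Definite 4-manifolds}

Reversing orientation if necessary, we assume in this section that $X$ is negative definite. By Donaldson's theorem \cite{Do}, $H_2(X;\Z)$ has a basis $e_1,\dots,e_n$ with $e_i\cdot e_j=-\delta_{ij}$. For $c\in H^2(X;\Z)$, put $\epsilon_i=\langle c,e_i\rangle$. Then $c\in\cC(X)$ if and only if every $\epsilon_i$ is $\pm1$. So $\Phi_\gamma$ is a function on the cube $\{\pm1\}^n$.

\subsection{Proof of Theorem~\ref{main}}
Take $W=X$. For $a=4e_i$, formula \eqref{formula} gives
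\begin{equation}\label{lin}
\Phi_{\gamma_a}=\frac{64\epsilon_i-16\epsilon_i}{48}=\epsilon_i .
\end{equation}
For $a=2(e_i+e_j+e_k)$ with $i<j<k$, put $S=\epsilon_i+\epsilon_j+\epsilon_k$. Then $S^3=7S+6\epsilon_i\epsilon_j\epsilon_k$ on the cube, so
\begin{equation}\label{cub}
\Phi_{\gamma_a}=\frac{S^3-S}{6}=\epsilon_i\epsilon_j\epsilon_k+\epsilon_i+\epsilon_j+\epsilon_k .
\end{equation}
The square-free monomials in the $\epsilon_i$ are linearly independent functions on the cube. Hence the image of $\Phi$ has rank at least $n+\binom n3$.

For any loop, choose lifts $u_i\in H^2(E_\gamma;\Z)$ of the basis dual to $e_1,\dots,e_n$. Then $\Phi_\gamma=I_{E_\gamma}(\sum\epsilon_iu_i)$ is an odd polynomial of degree at most three. So the image of $\Phi$ lies in a rational vector space of dimension $n+\binom n3$. Composing with the coordinates of this space gives rational numbers with uniformly bounded denominators, because a fixed multiple of the rational class $p_1\in H^4(B\mathrm{Top};\Q)$ is integral \cite{KS}. The image is therefore free abelian of rank $n+\binom n3$.

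By Corollary~\ref{vanish}, $\Phi$ factors through the cokernel of $i_*$. This cokernel is an abelian group that surjects onto $\Z^{n+\binom n3}$, and such a surjection splits. \qed

\begin{proof}[Proof of Corollary~\ref{disk}]
We may assume that the Euler number is $-m<0$. Then $W$ embeds in $X=m\bCP^2$ as a neighborhood of a sphere in the class $e_1+\dots+e_m$. Let $a$ be four times this class. The loop $\gamma_a$ is supported in $W$. At $\epsilon=(1,\dots,1)$, formula \eqref{formula} gives $\Phi_{\gamma_a}=(4m^3-m)/3\ne0$. If a nonzero multiple of $\gamma_a$ came from $\pi_1\Diff_\partial(W)$, its extension by the identity would be a smoothable loop on $X$. This contradicts Corollary~\ref{vanish}.
\end{proof}

\subsection{Proof of Theorem~\ref{six}}
Take $X=\bCP^2$ and $M_k=M(2ke_1,\CP^3)$. This is a smooth manifold, and (a) holds by Proposition~\ref{build}. It is simply connected, and $\chi(M_k)=6$. By \eqref{formula}, every class $u$ that generates $H^2(M_k;\Z)/\Z t$ satisfies
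\begin{equation}\label{Mk}
|I_{M_k}(u)|=(k^3-k)/6 .
\end{equation}
If a class $u$ restricts to $c\ne0$ on the fiber, then $u^2t$ evaluates to $c^2\ne0$. So the classes of square zero are exactly the multiples of $t$. The left side of \eqref{Mk} is thus a homeomorphism invariant, and the $M_k$ are pairwise non-homeomorphic.

Suppose that $M_k$ is homeomorphic to the total space of a smooth bundle over $S^2$ with fiber $X'$. Then $X'$ is a closed connected oriented 4-manifold with $\chi(X')=3$. The pullback of the generator of $H^2(S^2;\Z)$ has square zero, so it equals $mt$ for some integer $m$. Pairing this class with $p_1(M_k)$ gives $\sigma(X')=-m$. Since $\sigma(X')\equiv\chi(X')\bmod2$, we have $m\ne0$.

As $\pi_2(M_k)=H_2(M_k)$ and $t$ is primitive, the homotopy exact sequence gives $\pi_1(X')\cong\Z/m$. Hence $b_1(X')=0$ and $b_2(X')=1$, which forces $|m|=1$. Orient the base so that $m=1$. Then $X'$ is simply connected and negative definite, and $H^2(X';\Z)=H^2(M_k;\Z)/\Z t$. A generator of this group lies in $\cC(X')$. Corollary~\ref{vanish} now contradicts \eqref{Mk}, since $k\ge2$. \qed

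\subsection{Proof of Theorem~\ref{pseudo}}
Let $\mathcal D=\pi_0\Diff_\partial(X\times I)$. This group is abelian, because two elements can be represented with supports over disjoint subintervals of $I$.

For $F\in\mathcal D$, Theorem~\ref{PQ} and Lemma~\ref{straighten} give a loop $\gamma$ with $M_F\cong E_\gamma$. Put $\Phi_F=\Phi_\gamma$. This depends only on the oriented manifold $M_F$ and the inclusion $X\subset M_F$, so it does not depend on the choice of path. Given paths $F_s$ and $F_s'$ for $F$ and $F'$, we may use $F_sF_s'$ for $FF'$. So $F\mapsto\Phi_F$ is a homomorphism by Lemma~\ref{hom}.

If $F$ is trivial in $\pi_0P(X)$, we can choose the path to be smooth, and then $\Phi_F=0$ by Lemma~\ref{straighten} and Corollary~\ref{vanish}. Thus the homomorphism factors through the image of $\mathcal D$ in $\pi_0P(X)$. By Proposition~\ref{build}(i), the linearly independent functions \eqref{lin} and \eqref{cub} all have the form $\Phi_F$. The corresponding diffeomorphisms $F$ freely generate the required abelian subgroup. \qed

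\section{Indefinite 4-manifolds}

\subsection{Proof of Theorem~\ref{indef}}
After reversing orientation we may assume $p<q$, so that $r=p$ and
\[
X\cong(q-p)\bCP^2\ \#\ r(S^2\times S^2).
\]
Write $X=W\cup_{S^3}Y$, where $W$ is the punctured $(q-p)\bCP^2$. Then $Y$ contains disjoint punctured copies $Y_1,\dots,Y_r$ of $S^2\times S^2$. The product of two reflections of $S^2$ preserves the orientation of $S^2\times S^2$ and acts by $-1$ on $H^2$. After an isotopy it is the identity on a ball. This gives commuting diffeomorphisms $f_1,\dots,f_r$ of $X$, where $f_i$ is supported in the interior of $Y_i$ and acts by $-1$ on $H^2(Y_i)$.

\emph{The bundle.} Let $e_1\in H_2(W;\Z)$ be the class of an exceptional sphere, and let $M=M(4e_1,\CP^3)$. By Proposition~\ref{build}(ii), $M$ is a topological $X$-bundle over $S^2$ that contains the smooth product subbundle $Y\times S^2$. The maps $f_i\times\id$ extend by the identity to commuting diffeomorphisms of $M$ that preserve each fiber. Their mapping torus
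\[
E=(\R^r\times M)/\Z^r
\]
is a smooth manifold, and it is a topological $X$-bundle over $T^r\times S^2$. The bundle $H^+(E)$ is a sum of $r$ line bundles, the $i$-th of which is nontrivial exactly along the $i$-th circle. So $w_r(H^+(E))$ is the pullback of the generator of $H^r(T^r;\Z/2)$.

\emph{A characteristic class on $E$.} Let $c\in\cC(X)$ vanish on $Y$ and take the value $1$ on each standard generator of $H_2(W;\Z)$. By \eqref{serre}, $c$ has a lift $u_0\in H^2(M;\Z)$ with $u_0\equiv w_2(M)$. On the spin manifold $Y\times S^2$, this lift restricts to an even multiple of $t$. Subtracting that multiple, we may assume that $u_0$ vanishes on $Y\times S^2$. By \eqref{formula}, $I_M(u_0)=1$.

Consider the spin$^c$ structure on $M$ with first Chern class $u_0$. On the simply connected manifold $Y\times S^2$, it is induced by the product spin structure. Since $\partial Y_i$ is connected, $f_i$ has a lift to the spin structure of $Y_i$ that is the identity near $\partial Y_i$. Thus $f_i\times\id$ lifts to the spin$^c$ structure of $M$, by a map that is the identity outside $Y_i\times S^2$. These lifts have disjoint supports, so they commute, and they define a spin$^c$ structure on $E$. Its first Chern class $u$ satisfies $u\equiv w_2(E)$ and $u|_M=u_0$.

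\emph{The contradiction.} Suppose that $E$ is isomorphic to a smooth bundle $E'$. Stiefel--Whitney classes are topological invariants, and the base is stably parallelizable. So $u$ is an integral lift of $w_2$ of the vertical tangent bundle of $E'$, and it is the first Chern class of a vertical spin$^c$ structure. Theorem~\ref{constraint} gives
\[
0=\langle w_r(H^+(E))\,c_1(D),[T^r\times S^2]\rangle=\langle c_1(D),[\mathrm{pt}\times S^2]\rangle \bmod 2 .
\]
Apply \eqref{index} to the restriction of $E'$ over $\mathrm{pt}\times S^2$, whose total space is homeomorphic to $M$. The last number is $\pm I_M(u_0)=\pm1$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{all}}
If $\gamma$ is smoothable, then $E_\gamma$ is a smoothable manifold, so $K_\gamma=0$. Thus $K$ factors through the cokernel of $i_*$.

Given $a\in H_2(X;\Z)$, choose $N$ as in Theorem~\ref{jupp} with $w\equiv a\cdot a$. By Proposition~\ref{build}(iii), the loop $\gamma(a,N)$ satisfies $K_\gamma(c)=\langle c,a\rangle\bmod2$ for all $c$. Hence $K$ maps onto $\operatorname{Hom}(H^2(X;\Z),\Z/2)\cong H_2(X;\Z/2)$. \qed

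\end{document}
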